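# A sharp mass–charge inequality and a charged Penrose inequality with negative cosmological constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charged positive energy theorems for asymptotically anti-de Sitter data give the linear bound $m\ge |Q|$. For time-symmetric spin data in every dimension $n\ge3$, and for maximal Einstein–Maxwell data in dimension three, we prove the optimal bound: $m$ is at least the mass of the extremal Reissner–Nordström–AdS black hole of charge $Q$. Charged matter is allowed. This proves a conjecture of Cha and Khuri for these data. We also prove the sharp charged Riemannian Penrose inequality, with possibly disconnected boundary, whenever $m\le |Q|+\frac12|Q|^{n/(n-2)}$. The proof uses a nonlinear Dirac equation.

## 1. Introduction

### 1.1 Setting

Let $n\ge3$, $k=n-2$ and $\omega=|S^{n-1}|$. Write the hyperbolic metric as $g_0=\frac{dr^2}{1+r^2}+r^2g_{S^{n-1}}$.

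Throughout, $(M^n,g)$ is a smooth connected spin manifold with a smooth vector field $E$. It is the union of a compact set and one end $[r_0,\infty)\times S^{n-1}$. Its boundary is compact and may be empty or disconnected. With $\dot g=g-g_0$, we assume that for some $\tau>n/2$,
$$|\dot g|+|\nabla^{g_0}\dot g|+|(\nabla^{g_0})^2\dot g|+|E|=O(r^{-\tau}),$$
and that $r(R_g+n(n-1))$ and $\operatorname{div}E$ are integrable on the end.

Let $\Sigma_R=\{r=R\}$, and let $M_R$ be the compact region inside it. The unit normal $\nu$ points towards infinity on $\Sigma_R$ and into $M$ on $\partial M$. The mean curvature $H$ is the tangential divergence of $\nu$.

The charge and the Chruściel–Herzlich mass functional [CH] are
$$Q=\frac1\omega\lim_{R\to\infty}\int_{\Sigma_R}E\cdot\nu,$$
$$\mathfrak m(N)=\frac1{2(n-1)\omega}\lim_{R\to\infty}\int_{\Sigma_R}\big(N(\operatorname{div}\dot g-d\operatorname{tr}\dot g)+\operatorname{tr}\dot g\,dN-\dot g(\nabla N,\cdot)\big)(\nu).$$
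The second integral is computed with $g_0$. The function $N$ lies in the span of $\sqrt{1+r^2}$ and $r\vartheta^1,\dots,r\vartheta^n$, where $\vartheta\in S^{n-1}$. Let $m_0,\dots,m_n$ be the values of $\mathfrak m$ on this basis. Put
$$N_o=\cosh d_{g_0}(o,\cdot),\qquad m=\inf_{o\in\mathbb H^n}\mathfrak m(N_o).$$
Then $m\ge0$ exactly when $m_0\ge(\sum_{i\ge1} m_i^2)^{1/2}$. In that case $m=(m_0^2-\sum_{i\ge1} m_i^2)^{1/2}$ is the usual invariant mass.

Let $\omega r_A^{n-1}$ be the infimum of the areas of smooth closed hypersurfaces separating $\partial M$ from infinity. Set $r_A=0$ if $\partial M=\emptyset$.

Our hypotheses are the charged dominant energy condition and weak trapping:
$$R_g+n(n-1)\ge(n-1)k|E|^2+2(n-1)|\operatorname{div}E|,\qquad H\le0\ \text{ on }\partial M.\tag{1}$$

The Reissner–Nordström–AdS (RN–AdS) black hole with charge $Q\neq0$ and horizon radius $\rho$ has mass
$$m_Q(\rho)=\tfrac12\big(\rho^k+\rho^n+Q^2\rho^{-k}\big).$$
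This function has a unique minimum, at the extremal radius $r_Q$:
$$Q^2=r_Q^{2k}\Big(1+\frac nk r_Q^2\Big),\qquad m_{\rm ext}(Q):=m_Q(r_Q)=r_Q^k+\frac{n-1}{k}r_Q^n>|Q|.$$
Set $m_{\rm ext}(0)=0$.

### 1.2 Previous results

Following Witten [Wi] and Gibbons–Hull [GH], Wang and Xu [WX, Theorem 5.2] bounded the energy of three-dimensional asymptotically AdS Einstein–Maxwell data from below. Their bounds are homogeneous of degree one in the charges, and their energy condition contains extra terms linear in the magnetic field.

Rallabhandi [Ral] proved the supersymmetric (BPS) inequalities for exact Maxwell fields. Raulot [Rau] proved electrically charged positive energy theorems in all dimensions. Under (1), his Theorems 4 and 5 give $m\ge|Q|$. To my knowledge this is the best previous general bound in terms of the charge.

The RN–AdS solution with $m=|Q|\ne0$ is a naked singularity. Cha and Khuri [CK, §6] therefore conjectured that the charged dominant energy condition implies $m\ge m_{\rm ext}(Q)$.

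The charged AdS Penrose conjecture asserts further that $r_A\le r_+(m,Q)$, the outer horizon radius of the RN–AdS solution with the same mass and charge; see [EH, §3.3]. It is known in special classes, such as spherical symmetry [KMM]. Recent OpenAI preprints give the uncharged inequality $m\ge\frac12(r_A+r_A^3)$ for $n=3$ [O1, O2], and the charged inequality with zero cosmological constant [O3]. We do not use these results.

### 1.3 New results

**Theorem A.** *Assume (1). Then:*

1. $m\ge m_{\rm ext}(Q)$.
2. *If $Q\ne0$ and $r_Q\le r_A\le|Q|^{1/k}$, then*
$$m\ge\tfrac12\big(r_A^{n-2}+r_A^n+Q^2r_A^{2-n}\big).$$
3. $m\ge|Q|+\frac12r_A^n$.

*In particular, $r_A\le r_+(m,Q)$ whenever $Q\neq0$ and $m\le|Q|+\frac12|Q|^{n/k}$.*

*Part 1 is optimal for every $Q$, even among data on $\mathbb R^n$. Equality holds in part 2 for every nonextremal RN–AdS exterior in the stated range.*

All three parts follow from one family of inequalities.

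**Theorem B.** *Assume (1). For all $a>0$ and $0\le b\le a\sqrt{n/k}$,*
$$m\ \ge\ \sqrt{1+b^2}\,|Q|+\frac{na^2-kb^2}{2(n-1)a}\,r_A^{n-1}-\frac{a^k(a^2+b^2)}{2(n-1)}.\tag{2}$$

We now state the consequence in the notation of [WX]. There $\Lambda=-3\kappa^2$, $p$ is the second fundamental form, $(E_0,\mathbf c)$ is the mass vector, and
$$\mu=\tfrac12\big(R_g+(\operatorname{tr}p)^2-|p|^2\big)+3\kappa^2-|E|^2-|B|^2.$$

**Corollary C.** *Let $(M^3,g,p,E,B)$ be an oriented asymptotically AdS Einstein–Maxwell initial data set without boundary, as in [WX, Definition 3.1]. Suppose that*
$$\operatorname{tr}p=0,\qquad \tfrac12\mu\ge\sqrt{(\operatorname{div}E)^2+(\operatorname{div}B)^2}.\tag{3}$$
*Let $q$ and $q_B$ be the electric and magnetic charges, and put $Q^2=q^2+q_B^2$. Then $E_0\ge\sqrt{|\mathbf c|^2+\mathcal M^2}$, where*
$$\mathcal M=\frac{1}{3\sqrt6\,\kappa}\Big(\sqrt{1+12\kappa^2Q^2}+2\Big)\Big(\sqrt{1+12\kappa^2Q^2}-1\Big)^{1/2}.$$

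The energy condition in (3) is weaker than that of [WX] and has no $\kappa|B|$ term. For small charge, $\mathcal M=|Q|+\frac12\kappa^2|Q|^3+\cdots$. For large charge, $\mathcal M\sim2\cdot3^{-3/4}\kappa^{1/2}|Q|^{3/2}$, so the gain over the linear bounds is an unbounded factor.

**Scope.** We do not treat general nonmaximal data, angular momentum terms, or rigidity. For $r_A>|Q|^{1/k}$, part 3 is weaker than the conjectured Penrose bound.

### 1.4 Method

We add to Witten's identity the divergence of a vector field that depends nonlinearly on the spinor. The length of a spinor bilinear serves as a radial coordinate, so no foliation is needed. Completing the square gives a semilinear Dirac equation, which we solve by degree theory.

The nonlinearity is built from a planar charged black hole, in the spirit of the fake superpotentials used for symmetric solutions (see [KR]). The boundary is handled by a spinorial form of doubling (compare [BM]). Its area enters through max-flow/min-cut duality [St].

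## 2. The profile functions

In §§2–5 we fix $a>0$ and $0\le b<a\sqrt{n/k}$. Put
$$T=\frac{na^2-kb^2}{2(n-1)a}>0,\qquad c_\infty=\frac{a^k(a^2+b^2)}{2(n-1)}.$$
For $\rho\ge a$ let
$$t=a/\rho,\qquad P=\rho^2(1-t^n)-b^2t^k(1-t^k),\qquad e=bt^k/\rho.$$
The reason for this choice is that $(1-t^k)^2+P$ is the squared lapse of RN–AdS with horizon radius $a$ and $Q^2=a^{2k}(1+b^2)$.

We have $P(a)=0$ and $\frac{d}{d\rho}(\rho^kP)=\rho^{n-1}(n-ke^2)>0$. So for $\rho>a$ we may set
$$s=\sqrt P,\qquad x=s/\rho,\qquad y=ds/d\rho.$$
The derivative identity then reads
$$2xy+kx^2+ke^2=n.\tag{4}$$
By definition, $x^2+e^2(1-t^k)/t^k=1-t^n$. The Cauchy–Schwarz inequality gives
$$(x+e)^2\le\frac{1-t^n}{1-t^k}<\frac nk\le3.\tag{5}$$
Together, (4) and (5) give $y>ke\ge0$. Hence $\rho\mapsto s$ is an increasing bijection from $[a,\infty)$ to $[0,\infty)$. Since $\frac{dP}{d\rho}(a)>0$, $\rho$ is a smooth function of $s^2$, including at $s=0$.

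From now on these quantities are functions of $s$, and a prime denotes $d/ds$. Define
$$\phi=b(1-t^k),\qquad W_0=\frac{y+kx}{n-1},\qquad F=sW_0=\frac{\rho\,(n+kx^2-ke^2)}{2(n-1)}.$$
Using (4), $\rho\,dx/d\rho=y-x$ and $\rho\,de/d\rho=-(n-1)e$, we find $d\phi/d\rho=ke$ and $dF/d\rho=xy+ke^2$. Therefore
$$\phi'=\frac{ke}{y}\in[0,1),\qquad 0\le\phi\le s,\qquad F'=x+e\phi'\in[0,2],\qquad F(0)=T.\tag{6}$$
As $s\to\infty$, we have $x^2=1-a^k(a^2+b^2)\rho^{-n}+o(\rho^{-n})$ and $e^2=o(\rho^{-n})$. Hence
$$s(W_0-1)=(c_\infty+o(1))\,s^{1-n},\qquad \phi=b+O(s^{-k}).\tag{7}$$

Given a unit vector $\xi$ and a vector $G$ in $\mathbb R^n$, define for $w\in\mathbb R$ and $Y\in\mathbb R^n$
$$\mathcal B(w,Y)=nw^2+2w\,Y\cdot\xi-k|Y|^2-n+k|G|^2 .$$

**Lemma 1.** *For $s>0$,*
$$\mathcal B(W_0,\ sW_0'\xi-\phi'G)=k(1-\phi'^2)\,|G-e\xi|^2\ge0.$$

*Proof.* Put $\Delta=G-e\xi$ and $z=x-W_0$. By (6), $sW_0'\xi-\phi'G=z\xi-\phi'\Delta$. Also $W_0-kz=y$. Expand $\mathcal B$ in $\Delta$. The constant term is
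$$(W_0+z)(nW_0-kz)-n+ke^2=x(2y+kx)-n+ke^2=0.$$
The linear term is $2(ke-y\phi')\,\Delta\cdot\xi=0$. The quadratic term is $k(1-\phi'^2)|\Delta|^2$. ∎

The function $W_0$ has a pole $T/s$ at $s=0$. Cutting it off leaves room for a second function $\eta$, which will produce the area term.

**Lemma 2.** *Let $L\ge0$ and $\varepsilon>0$. There are smooth functions $W,\eta$ on $[0,\infty)$ and a constant $\eta_\infty\ge T-\varepsilon$ with the following properties.*

*(a) Near $0$, $W$ is constant and $\eta=0$. For large $s$, $W=W_0$ and $\eta=\eta_\infty$.*

*(b) We have $\eta'\ge0$ and $\eta\le sW$. The functions $W$, $sW'$ and $s(W-1)$ are bounded.*

*(c) For all $s\ge0$, $|\xi|=1$, $|G|\le L$ and $|X|\le1$,*
$$\mathcal B(W,\ sW'\xi-\phi'G-\eta'X)\ge2L\eta'.$$

*Proof.* Take $h$ large. Choose a smooth concave nondecreasing function $\chi$ with $\chi(w)=w$ for $w\le h$ and $\chi$ constant on $[h+1,\infty)$. Set $W=\chi(W_0)$. By (6), $W_0\ge T/s$, so $W_0\ge h+1$ on $I=(0,T/(h+1))$.

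Choose $\eta$ with
$$\eta(0)=0,\qquad \eta'\in C_c^\infty(I),\qquad 0\le\eta'\le h-2L-1.$$
For large $h$ we can arrange that $\eta_\infty=\int\eta'\ge T-\varepsilon$. We have $\eta\le\min(hs,T)\le sW$. The rest of (a) and (b) follows from (6) and (7).

For (c) there are three cases.

*Case $W_0\le h$.* Here $\eta'=0$, and Lemma 1 applies.

*Case $h<W_0<h+1$.* Again $\eta'=0$. Let $\delta=1-\chi'(W_0)\in[0,1]$. Concavity gives $0\le W_0-W\le\delta$. Since $sW_0'=F'-W_0\le2-h$, we have
$$sW'\le0,\qquad sW'-sW_0'\ge\delta(h-2).$$
On $\{h\le w\le h+1,\ z\le0\}$, the function $\beta(w,z)=\mathcal B(w,z\xi-\phi'G)$ satisfies
$$\partial_z\beta\ge2h-2kL,\qquad \partial_w\beta\le2n(h+1)+2L.$$
For large $h$ it follows that
$$\beta(W,sW')-\beta(W_0,sW_0')\ge\delta\big[(2h-2kL)(h-2)-2n(h+1)-2L\big]\ge0.$$
Now apply Lemma 1.

*Case $W_0\ge h+1$ or $s=0$.* Here $W\ge h$ and $W'=0$. The vector $Y=-\phi'G-\eta'X$ has $|Y|\le h-L-1$. Hence
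$$\mathcal B(W,Y)\ge(W-|Y|)(nW+k|Y|)-n\ge(L+1)nh-n\ge2L\eta'.\qquad∎$$

Fix $W$ and $\eta$ as in Lemma 2, with $L=\sup_M|E|$. Fix also an angle $\theta\in\mathbb R$.

## 3. A nonlinear Witten inequality

Let $\mathbb S$ be the sum of two copies of the complex spinor bundle. Let $\langle\cdot,\cdot\rangle$ be the real part of its Hermitian product. Writing $\mathrm{cl}$ for Clifford multiplication, set
$$\gamma(Y)=\sqrt{-1}\,\mathrm{cl}(Y)\oplus\big(-\sqrt{-1}\,\mathrm{cl}(Y)\big),$$
and let $\gamma_0$ exchange the two summands.

In an orthonormal frame, $\gamma_0,\gamma_1,\dots,\gamma_n$ are symmetric, pairwise anticommuting involutions. Both $\gamma$ and $\gamma_0$ are parallel. Repeated Latin indices are summed from $1$ to $n$. Put $D=\gamma_i\nabla_i$.

For a spinor $\psi$ define
$$V=\langle\psi,\gamma_0\psi\rangle,\qquad S_i=\langle\psi,\gamma_i\psi\rangle,\qquad s=|S|,\qquad \xi=S/s.$$
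If $S=0$, let $\xi$ be any unit vector. The spinors $\gamma_0\psi,\dots,\gamma_n\psi$ are orthogonal and have length $|\psi|$, so
$$V^2+s^2\le|\psi|^4.\tag{8}$$
We evaluate $W,\phi,\eta$ at $s=|S|$. They are smooth functions of the vector $S$, and $W',\phi',\eta'$ vanish at $s=0$.

For a spinor-valued one-form $\alpha$ put $\Theta(\alpha)=|\alpha|^2-|\gamma_i\alpha_i|^2$. The Schrödinger–Lichnerowicz formula says that
$$\operatorname{div}U=\Theta(\nabla\psi)+\tfrac14R_g|\psi|^2,\qquad U_i=\langle\psi,\nabla_i\psi-\gamma_iD\psi\rangle.\tag{9}$$

Let $X$ be a measurable vector field with $|X|\le1$. For each sign define
$$\begin{aligned}
\Phi^\pm&=V\cos\theta\pm\phi\sin\theta,\\
J^\pm&=\tfrac2{n-1}U+WS-\Phi^\pm E,\\
Y^\pm&=sW'\xi\mp\phi'\sin\theta\,E\mp\eta'X,\\
\zeta_i^\pm&=W\gamma_i\psi+Y_i^\pm\gamma(\xi)\psi-\cos\theta\,E_i\gamma_0\psi,\\
\bar\zeta^\pm&=\gamma_i\zeta_i^\pm,\\
A_i^\pm&=\tfrac{n-1}2\zeta_i^\pm-\tfrac12\gamma_i\bar\zeta^\pm .
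\end{aligned}$$
Since $Y^\pm=0$ when $S=0$, the choice of $\xi$ there is irrelevant. The maps $\zeta^\pm$ and $A^\pm$ are measurable in the base point, and continuous and odd in $\psi$. They satisfy
$$|\zeta^\pm|+|A^\pm|\le C|\psi|,\qquad \gamma_iA_i^\pm=-\tfrac12\bar\zeta^\pm.\tag{10}$$

**Proposition 3.** *Under (1), every smooth spinor $\psi$ satisfies*
$$\operatorname{div}J^\pm\mp X\cdot\nabla\big(\eta(s)\big)\ \ge\ \tfrac2{n-1}\,\Theta(\nabla\psi+A^\pm).$$

*Proof.* We drop the superscripts. We have $\operatorname{div}S=2\langle\gamma_i\psi,\nabla_i\psi\rangle$ and $\nabla_iV=2\langle\gamma_0\psi,\nabla_i\psi\rangle$. Where $s>0$, we also have $\nabla_is=2\langle\gamma(\xi)\psi,\nabla_i\psi\rangle$. Hence, everywhere,
$$\operatorname{div}(WS-\Phi E)\mp X\cdot\nabla(\eta(s))=2\langle\zeta_i,\nabla_i\psi\rangle-\Phi\operatorname{div}E.$$
By (10), the polarization of $\Theta$ satisfies $\Theta(A,\alpha)=\frac{n-1}2\langle\zeta_i,\alpha_i\rangle$. Completing the square in (9) gives
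$$\begin{aligned}
&\operatorname{div}J\mp X\cdot\nabla(\eta(s))-\tfrac2{n-1}\Theta(\nabla\psi+A)\\
&\qquad=\tfrac12\big(|\bar\zeta|^2-(n-1)|\zeta|^2\big)+\frac{R_g|\psi|^2}{2(n-1)}-\Phi\operatorname{div}E.
\end{aligned}\tag{11}$$
By (6) and (8), $|\Phi|\le|\psi|^2$. So by (1), the last two terms sum to at least $\frac12(k|E|^2-n)|\psi|^2$.

Next, $\bar\zeta=nW\psi+\gamma(Y)\gamma(\xi)\psi-\cos\theta\,\gamma(E)\gamma_0\psi$. The Clifford relations give
$$\begin{aligned}
|\zeta|^2&=\big(nW^2+2W\,Y\cdot\xi+|Y|^2+\cos^2\theta\,|E|^2\big)|\psi|^2,\\
|\bar\zeta|^2&=\big(n^2W^2+2nW\,Y\cdot\xi+|Y|^2+\cos^2\theta\,|E|^2\big)|\psi|^2-2\cos\theta\;\mathcal C(Y),
\end{aligned}$$
where $\mathcal C(Y)=\langle\gamma(Y)\gamma(\xi)\psi,\gamma(E)\gamma_0\psi\rangle$. This expression is linear in $Y$, and
$$\mathcal C(\xi)=\langle\gamma(E)\psi,\gamma_0\psi\rangle=0,\qquad \mathcal C(E)=|E|^2\langle\gamma(\xi)\psi,\gamma_0\psi\rangle=0.$$
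Hence $|\mathcal C(Y)|=\eta'|\mathcal C(X)|\le L\eta'|\psi|^2$.

With $G=\pm\sin\theta\,E$, the right side of (11) is therefore at least
$$\tfrac12\big(\mathcal B(W,Y)-2L\eta'\big)|\psi|^2.$$
This is nonnegative by Lemma 2(c). ∎

## 4. The integrated inequality

### 4.1 The spinor at infinity

Fix $o\in\mathbb H^n$. On $\mathbb H^n$ the connection $\nabla_i-\frac12\gamma_i$ is flat. Take a parallel section whose value at $o$ is a unit $+1$ eigenvector of $\gamma_0$. Its bilinears satisfy
$$\nabla V=0,\qquad \nabla|\psi|^2=S,\qquad \nabla_iS_j=|\psi|^2\delta_{ij},$$
with $V(o)=1$ and $S(o)=0$. Therefore
$$V=1,\qquad |\psi|^2=N_o,\qquad |S|=s_o:=\sinh d_{g_0}(o,\cdot).\tag{12}$$
Transfer this section to the end of $M$ by the usual symmetric identification of $g_0$-orthonormal and $g$-orthonormal frames. Cut it off so that it vanishes outside the end, and call the result $\psi_0$. The identities (12) hold for $\psi_0$ at large $r$.

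On a closed hypersurface with unit normal $\nu$, define
$$\mathcal D=-\gamma(\nu)\sum_{j\ \rm tangential}\gamma_j\nabla_j,\qquad \widehat{\mathcal D}=\tfrac2{n-1}\mathcal D+\gamma(\nu).$$
Both operators are formally self-adjoint, and $U\cdot\nu=\langle\psi,\mathcal D\psi\rangle$. Differentiating $\nu$ gives
$$\mathcal D\gamma(\nu)+\gamma(\nu)\mathcal D=-H\gamma(\nu),\qquad \mathcal D\gamma_0=\gamma_0\mathcal D.\tag{13}$$
In particular,
$$\gamma(\nu)v=-v\quad\Longrightarrow\quad\langle v,\mathcal Dv\rangle=-\tfrac12H|v|^2,\quad V(v)=0,\quad S(v)=-|v|^2\nu.\tag{14}$$

We use the standard identification of Witten's boundary term with the mass [CH, §4]; for $n=3$ see also [WX, (5.1)]. With $\widehat\nabla_i=\nabla_i-\frac12\gamma_i$, it states that $|\widehat\nabla\psi_0|=O(r^{1/2-\tau})$ and
$$\lim_{R\to\infty}\int_{\Sigma_R}\langle\psi_0,\widehat\nabla_\nu\psi_0-\gamma(\nu)\gamma_i\widehat\nabla_i\psi_0\rangle=\tfrac{n-1}2\,\omega\,\mathfrak m(N_o).$$
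Since $\tau>n/2$, this gives
$$\int_{\Sigma_R}\langle\psi_0,\widehat{\mathcal D}\psi_0\rangle\to\omega\,\mathfrak m(N_o),\qquad\int_{\Sigma_R}|\widehat{\mathcal D}\psi_0|^2\to0.\tag{15}$$

Fix $R$ so large that (12) holds on $\Sigma_R$ and $\frac H{n-1}\ge\frac12+|E|$ there.

### 4.2 The choice of $X$

**Lemma 4.** *There is a measurable vector field $X$ on $M_R$ with $|X|\le1$ such that*
$$\int_{M_R}X\cdot\nabla f\ \ge\ \beta\,\omega r_A^{n-1}-\int_{\Sigma_R}|\beta-f|$$
*for all $\beta\in\mathbb R$ and all smooth $f$ vanishing on $\partial M$.*

*Proof.* If $\partial M=\emptyset$, take $X=0$. Otherwise, extend $f$ smoothly and interpolate to the constant $\beta$ across a thin collar outside $\Sigma_R$. Almost every level set with value strictly between $0$ and $\beta$ is a smooth hypersurface separating $\partial M$ from infinity. Apply the coarea formula and shrink the collar to obtain
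$$|\beta|\,\omega r_A^{n-1}\le\int_{M_R}|\nabla f|+\int_{\Sigma_R}|\beta-f|.$$
Thus $(\nabla f,\ \beta-f|_{\Sigma_R})\mapsto\beta\omega r_A^{n-1}$ is a well-defined linear functional of norm at most $1$ on a subspace of $L^1(M_R;TM)\oplus L^1(\Sigma_R)$.

By the Hahn–Banach theorem, it is represented by a pair $(X,\sigma)$ with $|X|\le1$ and $|\sigma|\le1$:
$$\beta\omega r_A^{n-1}=\int_{M_R}X\cdot\nabla f+\int_{\Sigma_R}\sigma(\beta-f).$$
This gives the claim. ∎

We use this $X$ from now on.

### 4.3 Boundary conditions

Let $\mathcal H$ be the space of pairs $u=(u_+,u_-)\in H^1(M_R;\mathbb S\oplus\mathbb S)$ satisfying
$$u_-=\gamma(\nu)\gamma_0u_+\ \text{ on }\partial M,\qquad\gamma(\nu)u_\pm=-u_\pm\ \text{ on }\Sigma_R.\tag{16}$$
For $\lambda\in[0,1]$ put
$$\psi_+=\lambda\psi_0+u_+,\qquad\psi_-=u_-.$$
Quantities marked $\pm$ are evaluated on $\psi_\pm$. On $\Sigma_R$ define
$$\mathcal R(\psi)=(W-1)\,S\cdot\nu-\Phi^+E\cdot\nu+\eta_\infty-\eta .$$

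**Proposition 5.** *For every $u\in\mathcal H$ and $\lambda\in[0,1]$,*
$$\begin{aligned}
&\frac2{n-1}\sum_\pm\int_{M_R}\Theta(\nabla\psi_\pm+A^\pm)+\frac12\int_{\Sigma_R}|u|^2+\eta_\infty\,\omega r_A^{n-1}\\
&\qquad\le\int_{\Sigma_R}\Big(\lambda^2\langle\psi_0,\widehat{\mathcal D}\psi_0\rangle+2|\widehat{\mathcal D}\psi_0|^2+\mathcal R(\psi_+)-\tfrac12|u_+|^2\Big).
\end{aligned}\tag{17}$$

*Proof.* Both sides are continuous in $H^1$. Smooth pairs are dense in $\mathcal H$, because (16) is given by smooth subbundles. So we may assume that $u$ is smooth.

*The inner boundary.* The isometry $\gamma(\nu)\gamma_0$ anticommutes with $\gamma(\nu)$ and $\gamma_0$, and commutes with the tangential $\gamma_j$. Hence on $\partial M$,
$$s_-=s_+,\qquad S_-\cdot\nu=-S_+\cdot\nu,\qquad V_-=-V_+,\qquad\Phi^-=-\Phi^+.$$
By (13), $\sum_\pm\langle\psi_\pm,\mathcal D\psi_\pm\rangle=-H|\psi_+|^2$. Therefore
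$$(J^++J^-)\cdot\nu=-\tfrac2{n-1}H|\psi_+|^2\ge0\quad\text{on }\partial M.$$
Moreover, $f=\eta(s_+)-\eta(s_-)$ vanishes on $\partial M$, and $f\le\eta_\infty$.

Integrate Proposition 3 for both signs, recalling that $\nu$ points into $M$ on $\partial M$. Lemma 4 with $\beta=\eta_\infty$ gives
$$\begin{aligned}
&\frac2{n-1}\sum_\pm\int_{M_R}\Theta(\nabla\psi_\pm+A^\pm)+\eta_\infty\omega r_A^{n-1}\\
&\qquad\le\int_{\Sigma_R}\big(J^+\cdot\nu+\eta_\infty-\eta(s_+)\big)+\int_{\Sigma_R}\big(J^-\cdot\nu+\eta(s_-)\big).
\end{aligned}$$

*The outer boundary.* By (14), $\eta\le sW$ and $\phi\le s$,
$$J^-\cdot\nu+\eta(s_-)\le-\Big(\frac H{n-1}-|E|\Big)|u_-|^2\le-\tfrac12|u_-|^2.$$
The other integrand equals $\langle\psi_+,\widehat{\mathcal D}\psi_+\rangle+\mathcal R(\psi_+)$. By (14), $\langle u_+,\widehat{\mathcal D}u_+\rangle\le-\frac32|u_+|^2$. Self-adjointness and Young's inequality then give
$$\int_{\Sigma_R}\langle\psi_+,\widehat{\mathcal D}\psi_+\rangle\le\int_{\Sigma_R}\big(\lambda^2\langle\psi_0,\widehat{\mathcal D}\psi_0\rangle+2|\widehat{\mathcal D}\psi_0|^2-|u_+|^2\big).$$
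Combining these estimates proves (17). ∎

The right side of (17) can be bounded independently of $u$.

**Lemma 6.** *Let $v$ be a spinor at a point of $\Sigma_R$ with $\gamma(\nu)v=-v$.*

*(a) For fixed $R$, the quantity $\mathcal R(\lambda\psi_0+v)-\frac12|v|^2$ is bounded above, uniformly in the point, in $v$ and in $\lambda\in[0,1]$.*

*(b) As $R\to\infty$, uniformly in the point and in $v$,*
$$\mathcal R(\psi_0+v)-\tfrac12|v|^2\le c_\infty s_o^{1-n}-(\cos\theta+b\sin\theta)\,E\cdot\nu+o(R^{1-n}).$$

*Proof.* By (12) and (14), $V(\lambda\psi_0+v)=\lambda^2+2\lambda\langle\gamma_0\psi_0,v\rangle$. Hence
$$|V-\lambda^2|\,|E|\le\tfrac14|v|^2+4|\psi_0|^2|E|^2=\tfrac14|v|^2+O(R^{1-2\tau}),\tag{18}$$
and $R^{1-2\tau}=o(R^{1-n})$. All terms of $\mathcal R$ other than $-V\cos\theta\,E\cdot\nu$ are bounded independently of $R$, $\lambda$ and $v$. So
$$\mathcal R(\lambda\psi_0+v)-\tfrac12|v|^2\le C-\tfrac14|v|^2,$$
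with $C$ independent of $R$. This proves (a). It also proves (b) when $|v|\ge R^{1/4}$.

Suppose that $|v|\le R^{1/4}$ and $\lambda=1$. Then $s=s_o+O(R^{3/4})$, and $s_o$ is comparable to $R$. For large $R$ we therefore have $\eta=\eta_\infty$ and $W=W_0$. By (7),
$$|(W-1)S|=c_\infty s_o^{1-n}+o(R^{1-n}),\qquad|\phi-b|\,|E|=O(R^{-k-\tau})=o(R^{1-n}).$$
Together with (18), this proves (b). ∎

## 5. Solving the nonlinear Dirac equation

**Proposition 7.** *For $\lambda=1$ there exists $u\in\mathcal H$ such that*
$$D\psi_\pm=\tfrac12\bar\zeta^\pm(\psi_\pm).\tag{19}$$

By (10), any solution of (19) satisfies
$$\Theta(\nabla\psi_\pm+A^\pm)=|\nabla\psi_\pm+A^\pm|^2.\tag{20}$$

*Proof.* **Step 1: $D-1:\mathcal H\to L^2$ is an isomorphism.**

We use the following standard fact [BB, §§7–8]. Consider a Dirac-type operator on a compact manifold. Require the boundary values to lie in an eigenbundle of a self-adjoint involution that anticommutes with the tangential symbol. This boundary problem is elliptic. The operator is Fredholm from $H^1$ to $L^2$, and its cokernel consists of the smooth solutions of the adjoint problem.

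Here the tangential symbols are multiples of $\gamma(\nu)\gamma(Y)$ with $Y\perp\nu$. The involution on $\Sigma_R$ is $\gamma(\nu)$. The involution on $\partial M$ is
$$(u_+,u_-)\mapsto(-\gamma(\nu)\gamma_0u_-,\ \gamma(\nu)\gamma_0u_+).$$
Both anticommute with these symbols.

For pairs $u,w$, Green's formula reads
$$\int_{M_R}\big(\langle Du,w\rangle+\langle u,Dw\rangle\big)=\int_{\Sigma_R}\langle\gamma(\nu)u,w\rangle-\int_{\partial M}\langle\gamma(\nu)u,w\rangle.$$
So the adjoint operator is $-D-1$, with the same condition on $\partial M$ and with $\gamma(\nu)w=w$ on $\Sigma_R$. Under the respective boundary conditions,
$$\begin{aligned}
\int_{M_R}\langle(D-1)u,u\rangle&=-\int_{M_R}|u|^2-\frac12\int_{\Sigma_R}|u|^2,\\
\int_{M_R}\langle(-D-1)w,w\rangle&=-\int_{M_R}|w|^2-\frac12\int_{\Sigma_R}|w|^2.
\end{aligned}$$
Thus the kernel and cokernel vanish.

**Step 2: the solutions of (19), for $\lambda\in[0,1]$, form a bounded set in $\mathcal H$.**

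Write $\psi=(\psi_+,\psi_-)$ and $A=(A^+,A^-)$. By (17), (20) and Lemma 6(a),
$$\|\nabla\psi+A\|_{L^2(M_R)}+\|\psi\|_{L^2(\Sigma_R)}\le C_R.\tag{21}$$
Since $|A|\le C|\psi|$, it suffices to bound $\|\psi\|_{L^2(M_R)}$.

Suppose that these norms tend to infinity along a sequence of solutions $\psi_j$. Put $f_j=|\psi_j|/\|\psi_j\|_{L^2}$. By Kato's inequality and (21),
$$|\nabla f_j|\le Cf_j+\epsilon_j,\qquad\|\epsilon_j\|_{L^2(M_R)}\to0,\qquad\|f_j\|_{L^2(\Sigma_R)}\to0.$$
A subsequence converges weakly in $H^1$ and strongly in $L^2$ to some $f\ge0$. This limit has $\|f\|_{L^2}=1$, has zero trace on $\Sigma_R$, and satisfies $|\nabla f|\le Cf$ almost everywhere.

For $\delta>0$, the function $\log(f+\delta)$ is then $C$-Lipschitz on the connected manifold $M_R$, and it equals $\log\delta$ on $\Sigma_R$. So $f\le\delta\exp(C\operatorname{diam}M_R)$. Letting $\delta\to0$ gives $f=0$, a contradiction.

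**Step 3: the degree argument.**

Equation (19) is the fixed point equation of
$$K_\lambda(u)=(D-1)^{-1}\Big(\tfrac12\bar\zeta^+(\psi_+)-u_+-\lambda D\psi_0,\ \ \tfrac12\bar\zeta^-(\psi_-)-u_-\Big).$$
The nonlinearities are continuous in $\psi$ and have linear growth by (10). They therefore define continuous maps $L^2\to L^2$ that are bounded on bounded sets. By Rellich's theorem, $K:[0,1]\times\mathcal H\to\mathcal H$ is continuous and compact.

By Step 2, the Leray–Schauder degree of $\mathrm{id}-K_\lambda$ on a large ball centred at $0$ is defined and independent of $\lambda$. The map $K_0$ is odd. Borsuk's theorem [De, §8] says that an odd compact perturbation of the identity, with no zero on the boundary of such a ball, has odd degree. Hence $K_1$ has a fixed point. ∎

## 6. Proofs of the main results

### Theorem B

First let $b<a\sqrt{n/k}$. For each large $R$, insert the solution from Proposition 7 into (17). By (20), the first two terms on the left are nonnegative. The functions $W,\phi,\eta$ do not depend on $R$, so (15) and Lemma 6(b) give
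$$\eta_\infty\,\omega r_A^{n-1}\le\omega\,\mathfrak m(N_o)+c_\infty\int_{\Sigma_R}s_o^{1-n}-(\cos\theta+b\sin\theta)\,\omega Q+o(1).$$
Write $N_o=\sqrt{1+|z|^2}\sqrt{1+r^2}-r\,z\cdot\vartheta$ with $z\in\mathbb R^n$. Then
$$\lim_{R\to\infty}\int_{\Sigma_R}s_o^{1-n}=\int_{S^{n-1}}\big(\sqrt{1+|z|^2}-z\cdot\vartheta\big)^{1-n}d\vartheta=\omega,$$
because the integrand is the Jacobian of a Möbius transformation of $S^{n-1}$. Therefore
$$\mathfrak m(N_o)\ge(\cos\theta+b\sin\theta)\,Q+(T-\varepsilon)\,r_A^{n-1}-c_\infty .$$
Let $\varepsilon\to0$, maximize over $\theta$, and take the infimum over $o$. This gives (2). The endpoint $b=a\sqrt{n/k}$ follows by continuity. ∎

### Theorem A: the inequalities

For part 1 with $Q\neq0$, take $a=r_Q$ and $b^2=na^2/k$. The area term in (2) vanishes, and
$$m\ge a^k\Big(1+\frac nka^2\Big)-\frac{a^n}k=m_{\rm ext}(Q).$$

If $r_A>0$, taking $a=r_A$ in (2) gives
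$$m\ge\sqrt{1+b^2}\,|Q|+\tfrac12r_A^k(r_A^2-b^2),\qquad0\le b^2\le\tfrac nkr_A^2.$$
The choice $b=0$ is part 3. The choice $1+b^2=Q^2r_A^{-2k}$ is admissible exactly when $r_Q\le r_A\le|Q|^{1/k}$, and it gives part 2.

Taking $b=0$ and $a\to0$ in (2) covers part 1 when $Q=0$ and part 3 when $r_A=0$.

Finally, suppose that $Q\ne0$ and $m\le|Q|+\frac12|Q|^{n/k}$. Part 1 shows that $r_+(m,Q)\ge r_Q$ exists, and part 3 gives $r_A\le|Q|^{1/k}$. Either $r_A\le r_Q$, or part 2 gives $m_Q(r_A)\le m=m_Q(r_+)$. Since $m_Q$ increases on $[r_Q,\infty)$, we get $r_A\le r_+$ in both cases. ∎

### Theorem A: sharpness

For $Q=0$, hyperbolic space attains part 1. Let $Q\neq0$ and $\rho>r_Q$. The RN–AdS exterior is
$$g=\frac{dr^2}{f}+r^2g_{S^{n-1}},\qquad E=Qr^{1-n}\sqrt f\,\partial_r,\qquad f=\frac{2\,(m_Q(r)-m_Q(\rho))}{r^k},\qquad r\ge\rho.$$
It satisfies (1) with equality and has mass $m_Q(\rho)$. It has $r_A=\rho$, since radial projection to the horizon does not increase area. This gives equality in part 2. Letting $\rho\downarrow r_Q$ shows that part 1 is optimal.

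For examples on $\mathbb R^n$, take $g=d\ell^2+r(\ell)^2g_{S^{n-1}}$ and $E=q(\ell)r^{1-n}\partial_\ell$. The energy condition becomes
$$\frac{k(1-r_\ell^2)}{r^2}-\frac{2r_{\ell\ell}}r+n-kq^2r^{2-2n}\ge2|q_\ell|\,r^{1-n}.\tag{22}$$
It holds strictly on the cylinder $r\equiv\rho>r_Q$, $q\equiv Q$.

On one side of this cylinder, decrease $|q|$ slowly to $0$. Then close the cylinder with a smooth cap of nonnegative scalar curvature.

On the other side, keep $q=Q$ and make $r_\ell$ positive by a $C^2$-small change of $r$. Where $r_\ell>0$, condition (22) says exactly that
$$\mathsf M=m_Q(r)-\tfrac12r^kr_\ell^2$$
is a nondecreasing function of $r$. Continue $\mathsf M$ smoothly and monotonically to a nearby constant, keeping $\mathsf M<m_Q(r)$. The end is then exactly RN–AdS, with mass as close to $m_Q(\rho)$ as we wish.

Letting $\rho\downarrow r_Q$, the infimum of the mass over data on $\mathbb R^n$ with charge $Q$ is $m_{\rm ext}(Q)$. ∎

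### Corollary C

An oriented three-manifold is spin. Rescale so that $\kappa=1$. Choose $\alpha$ so that $\widetilde E=\cos\alpha\,E+\sin\alpha\,B$ has charge $\sqrt{q^2+q_B^2}$. By (3),
$$R_g+6=2\mu+|p|^2+2|E|^2+2|B|^2\ge2|\widetilde E|^2+4|\operatorname{div}\widetilde E|.$$
This is (1) for $n=3$. The decay and integrability assumptions of [WX] imply those of §1.1, and $(E_0,\mathbf c)=(m_0,m_1,m_2,m_3)$.

Apply part 1 of Theorem A and undo the scaling. The invariant mass is at least $\rho+2\kappa^2\rho^3$, where $\rho^2+3\kappa^2\rho^4=Q^2$. Solving for $\rho$ gives $\mathcal M$. ∎
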